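\documentclass[12pt,a4paper]{article}
\usepackage[width=17cm,height=23cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,mathrsfs}

\newcommand{\bc}{\mathbb{C}}
\newcommand{\bd}{\mathbb{D}}
\newcommand{\bp}{\mathbb{P}}
\newcommand{\bz}{\mathbb{Z}}
\newcommand{\cf}{\mathscr{F}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Fol}{\operatorname{Fol}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{section}

\title{\bf Directed harmonic currents with\\ disjoint supports on $\bp^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\cf$ be a singular holomorphic foliation by curves of degree $d$ on the projective space $\bp^n$. In 2010 Forn\ae ss and Sibony proved that for $n=2$ a generic $\cf$ is uniquely ergodic: it directs only one harmonic current of mass $1$. We show that this fails for $n=4$. For every sufficiently large $d$:

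1) on a non-empty open set of foliations of $\bp^4$, there are two leaves with disjoint closures, hence two directed harmonic currents with disjoint supports;

2) one of these two closures contains no singular point;

3) the Jouanolou foliation of $\bp^4$ and all nearby foliations have an exceptional minimal set.
\end{abstract}

\section{Introduction}

The distribution of the leaves of a holomorphic foliation by curves is described by its directed harmonic currents. Such currents exist as soon as the singular set is finite \cite{BS}. In the projective plane there is generically only one.

\begin{Thm}[Forn\ae ss--Sibony \cite{FS10}]\label{thm:FS}
A holomorphic foliation of $\bp^2$ with only hyperbolic singularities and without invariant algebraic curve directs a unique harmonic current of mass $1$.
\end{Thm}

Dinh, Nguy\^en and Sibony extended this to foliations of compact K\"ahler surfaces with hyperbolic singularities and no directed positive closed current \cite{DNS}. The hypotheses of Theorem~\ref{thm:FS} are generic on every $\bp^n$ in degree at least $2$ \cite{LNS}, and they rule out directed positive closed currents \cite{Br}. One may thus ask whether a generic foliation of $\bp^n$ is uniquely ergodic when $n\ge3$; see \cite{DS,Ng} for surveys of the subject and of its open problems. The proofs on surfaces intersect two currents, which cannot be done in higher dimension. A positive answer is known for a special class.

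\begin{Thm}[Lequen \cite{Le}]
A foliation by curves of $\bp^3$ with only hyperbolic singularities, with an invariant plane and without invariant algebraic curve directs a unique harmonic current of mass $1$.
\end{Thm}

On the topological side, Loray and Rebelo found open sets of foliations of $\bp^n$ whose leaves are all dense \cite{LR}. Density of leaves is however not generic in the plane.

\begin{Thm}[Alvarez--Deroin \cite{AD} for $d=2$, Gehlawat \cite{G1} for all $d\ge2$]
The Jouanolou foliation of degree $d$ of $\bp^2$ is structurally stable, and no foliation close to it has a dense leaf.
\end{Thm}

In these examples the leaves still have a common limit set, which contains all the singular points \cite{G2}; see also \cite{CR}. Our main result shows that in dimension four two leaves can stay apart, in a way that survives every small perturbation.

\begin{Thm}\label{thm:main}
For every sufficiently large $d$ there is a non-empty open set $\mathscr U$ of foliations by curves of degree $d$ on $\bp^4$ such that every $\cf\in\mathscr U$
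\begin{itemize}
\item has two leaves with disjoint closures, one of these closures containing no singular point;
\item directs two harmonic currents of mass $1$ with disjoint supports.
\end{itemize}
\end{Thm}

So unique ergodicity is not generic on $\bp^4$, in the sense of measure or of Baire category. By \cite{LNS,Br}, almost every member of $\mathscr U$ has only hyperbolic singularities, no invariant algebraic curve and no directed positive closed current.

Camacho, Lins Neto and Sad asked whether every leaf of a foliation of $\bp^2$ accumulates at a singular point \cite{CLS}. This holds for foliations of codimension one on $\bp^n$, $n\ge3$ \cite{LN99}. For foliations by curves of $\bp^4$ it fails near the most classical example.

\begin{Thm}\label{thm:jouanolou}
For every sufficiently large $d$, the Jouanolou foliation of $\bp^4$, defined by $\sum_{k\in\bz/5}x_{k-1}^d\,\partial_k$, and all foliations of degree $d$ close to it have an exceptional minimal set.
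\end{Thm}

The foliations of Theorem~\ref{thm:main} are defined by perturbations of $X+cY$, where $c\ne0$ is small, $m=d-2$, and
\begin{equation}\label{XY}
\begin{aligned}
X&=x_2^2x_4^m\,\partial_0+x_0^{m+2}\,\partial_1+x_0^2x_1^m\,\partial_2+x_2^{m+2}\,\partial_3+x_2^2x_3^m\,\partial_4,\\
Y&=x_4^d\,\partial_1+x_1^d\,\partial_3+x_3^d\,\partial_4.
\end{aligned}
\end{equation}
The field $Y$ is the Jouanolou field of the plane $\Pi=\{x_0=x_2=0\}$. It produces a persistent invariant set near $\Pi$, by the gradient flow method of \cite{AD} applied to a potential of the kind used in \cite{G1}. The other set cannot be placed on a surface disjoint from $\Pi$, since any two surfaces of $\bp^4$ meet. It is produced by $X$, which vanishes to order two along $\Pi$. We follow the leaves of $X$ along paths on which the five coordinates move one after the other, and we obtain an expanding attractor in the spirit of Smale and Williams \cite{Wi}. This is the main part of the paper.

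The choice of five variables has a real counterpart. For large $d$, near the point $(1,\dots,1)$, the Jouanolou system in the variables $u_k=x_k^d$ is close, up to a change of time, to the hypercycle equation $\dot u_k=u_ku_{k-1}$ of Eigen and Schuster. That equation has a stable periodic orbit in projective space from five variables on \cite{HMS}. This fact is not used in the proofs.

Our construction does not apply to $\bp^3$, where both questions remain open.

\section{Background}

We write $\partial_k=\partial/\partial x_k$, and $[x]$ for the point of $\bp^n$ defined by $x\in\bc^{n+1}\setminus\{0\}$.

\begin{Def}
Let $Z=\sum Z_k\partial_k$ be a homogeneous polynomial vector field of degree $d$ on $\bc^{n+1}$. A point $[x]$ is {\sl singular} if $Z(x)\in\bc x$. The other points are {\sl regular}. The integral curves of $Z$ project onto the {\sl leaves} of a foliation $\cf_Z$ of the set of regular points. When the singular set has codimension at least $2$, $\cf_Z$ is a {\sl foliation of degree $d$}.
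\end{Def}

The space $\Fol_d(\bp^n)$ of these foliations is obtained by taking $Z$ modulo scalars and modulo multiples of the radial field. The map $Z\mapsto\cf_Z$ is open. The fields whose singular points are all {\sl non-degenerate}, that is, simple zeros of a local generator of $\cf_Z$, form a dense open set. They have finitely many singular points.

\begin{Def}
A compact set is {\sl invariant} if it contains the leaf of each of its regular points. An {\sl exceptional minimal set} is a non-empty compact invariant set without singular points which is minimal for inclusion.
\end{Def}

By Zorn's lemma, every non-empty compact invariant set without singular points contains an exceptional minimal set.

\begin{Def}
A {\sl directed harmonic current} is a positive $dd^c$-closed current $T$ of bidimension $(1,1)$ such that $T\wedge\Omega=0$ for every local holomorphic $1$-form $\Omega$ vanishing on the leaves. Its {\sl mass} is $\langle T,\omega_{\rm FS}\rangle$.
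\end{Def}

Harmonic currents are obtained by averaging on leaves.

\begin{Thm}[Lins Neto \cite{LN00}; Forn\ae ss--Sibony \cite{FS05,FS08}]\label{thm:average}
Let $\cf\in\Fol_d(\bp^n)$, $d\ge2$, have only non-degenerate singularities. Then every leaf $L$ has a universal covering $\pi:\bd\to L$. Normalize the currents $\pi_*\big(\log^+\frac{r}{|\zeta|}\,[\bd]\big)$ to have mass $1$. Their cluster values as $r\to1$ are directed harmonic currents of mass $1$ supported in $\overline L$.
\end{Thm}

It is therefore enough to construct invariant sets.

In Sections~\ref{sec:geometry} and~\ref{sec:estimates}, the symbols $O(\cdot)$ and $o(1)$ refer to $m\to\infty$ and are uniform in all other data. Angles are in radians.

\section{Geometry of leaves for cyclic vector fields}\label{sec:geometry}

Indices are taken in $\bz/5$, and $d=m+2$.

\begin{Def}
A vector field $X=\sum_k X_k\partial_k$ on $\bc^5$ is {\sl cyclic} if $X_k=x_{k-1}^m\,g_k$, where each $g_k$ is one of the monomials $x_{k-1}^2$, $x_{k-2}^2$, $x_{k-3}^2$.
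\end{Def}

The Jouanolou field and the field $X$ of \eqref{XY} are cyclic. The class of cyclic fields is stable under cyclic shifts of the coordinates. Fix a cyclic field $X$ and put
\[
M_k:=\frac{X_k}{x_k},\qquad r_k:=\frac{M_{k+1}}{M_k}.
\]
The $r_k$ are Laurent monomials of degree $0$ whose product is $1$. The exponents of $r_k$ differ from those of $(x_k/x_{k-1})^m$ by bounded amounts. So, for large $m$, the map $[x]\mapsto(r_k)$ is a finite covering from the torus $\{x_0\cdots x_4\ne0\}\subset\bp^4$ onto the torus $\{\prod r_k=1\}$.

Some of the $r_k$ will be kept in a region slightly wider than a right half-plane. To describe it, let
\[
h(z):=\tfrac78\re z+\tfrac18|z|,\qquad \Theta:=\big\{\theta\in\bc:\ |\theta-\tfrac{73}{80}|\le\tfrac{9}{80}\big\}.
\]
The function $h$ is positively homogeneous and $1$-Lipschitz, and $h(z)\le|z|$. Along a smooth path in $\bc^*$,
\begin{equation}\label{dh}
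h(z)'\ge\tfrac78\re z'-\tfrac18|z'|.
\end{equation}

\begin{Lem}\label{lem:h}
\begin{enumerate}[(1)]
\item If $h(z)\ge5$, then $|z|\ge5$, $|\arg z|<1.715$ and $1-1/z\in\Theta$.
\item If $\theta\in\Theta$, then $|1/\theta|\le\frac54$, $\re(1/\theta)\ge\frac{40}{41}$, $|\arg\theta|<0.124$, and
\[
h(\theta\eta)\ge\tfrac{511}{640}\re\eta+\tfrac1{640}|\eta|\qquad\text{for all }\eta\in\bc.
\]
\end{enumerate}
\end{Lem}
\proof
(1) One has $\cos(\arg z)>-\frac17$. For $b=1/z$, the hypothesis reads $5|b|^2\le\frac78\re b+\frac18|b|$. Since $|b|\le\frac15$, this gives $|b-\frac7{80}|^2\le\frac1{200}+\frac{49}{6400}=(\frac9{80})^2$.

(2) The inverse of $\Theta$ is the disc with diameter $[\frac{40}{41},\frac54]$, and $\arcsin\frac9{73}<0.124$. Finally $h(\theta\eta)\ge\frac{73}{80}h(\eta)-\frac9{80}|\eta|$.
\endproof

Let $\Gamma_j$ be the real hypersurface $\{|r_{j-1}|=1\}$ of the torus. Let $S_j\subset\Gamma_j$ be defined by the following conditions:
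\begin{enumerate}[(S1)]
\item $h(r_{j-2})\ge5$;
\item $h(r_{j-3})\ge5$ or $|r_{j-3}|\ge\sqrt{\log m}$;
\item $\re r_{j-1}-\log|r_j|\ge4.5$;
\item $|r_{j-2}|\le m^2$, \ $|r_{j-2}r_{j-3}|\le m^4$, \ $|r_j|\ge m^{-6}$.
\end{enumerate}
For large $m$ the set $S_j$ is compact. It is not empty: take $r_{j-1}=1$, $r_{j-2}=r_{j-3}=5$ and $r_j=e^{-4}$.

\begin{Def}\label{def:path}
Let $Z$ be a homogeneous field of degree $d$, and let $[x]\in\Gamma_j$. The {\sl path} of $x$ is the curve $\sigma\mapsto x(\sigma)$, $\sigma\ge1$, with $x(1)=x$, given by
\[
x_j(\sigma)=x_j(1)\Big(1+\frac{\sigma-1}{m}\,r_{j-1}(x)\Big),\qquad \frac{dx_k}{dx_j}=\frac{Z_k}{Z_j}\quad(k\ne j).
\]
\end{Def}

Thus $x_j$ runs along a straight ray, and the other coordinates follow the integral curve of $Z$. The construction commutes with homotheties, so paths may be viewed in $\bp^4$.

\begin{Prop}\label{prop:return}
Let $m$ be large and $Z=X$. The path of each point of $S_j$ is defined up to a first time $\Sigma$ at which $|r_j|=1$. Denote by $\Phi(x)$ its endpoint. Then:
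\begin{enumerate}[(1)]
\item the path consists of regular points, and on it no coordinate other than $x_j$ vanishes;
\item $\Phi(x)$ lies in the interior of $S_{j+1}$, relative to $\Gamma_{j+1}$;
\item $\frac{d}{d\sigma}|r_{j-1}|>0$ at $\sigma=1$, and $\frac{d}{d\sigma}|r_j|>0$ at $\sigma=\Sigma$;
\item at points of $S_j$, the leaves cut $\Gamma_j$ transversally along curves on which $\phi:=\arg r_{j-1}$ is a local coordinate. The paths issued from such a curve define a local diffeomorphism from the $(\phi,\sigma)$-plane to the leaf, for $1\le\sigma\le\Sigma$. Along these curves $\Phi$ multiplies $|d\phi|$ by more than $4$.
\end{enumerate}
\end{Prop}

\section{Estimates along a path}\label{sec:estimates}

This section proves Proposition~\ref{prop:return}. After a shift of the coordinates, assume $j=0$. Fix a point $x\in S_0$, and let $r:=r_4(x)$, so that $|r|=1$. A prime denotes $d/d\sigma$. Along the path put
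\[
\xi_k:=m\log\frac{x_k(\sigma)}{x_k(1)}\quad(1\le k\le4),\qquad s:=\re\xi_4,\qquad f:=r_0(x(\sigma)),
\]
\[
R:=e^{\xi_4-\xi_3},\qquad \beta:=r_3(x)\,e^{\xi_3-\xi_2},\qquad \alpha:=r_2(x)\,e^{\xi_2},\qquad a:=\frac{e^{\xi_1}}{\alpha}.
\]
The function $f=x_0^{m+1}g_1/(x_1x_4^mg_0)$ is regular even where $x_0=0$.

We use a continuity argument. Until the end of Lemma~\ref{lem:exit}, let $\Sigma\le3m$ be maximal such that the path exists and satisfies
\begin{equation}\label{apriori}
|f|<1,\qquad |a|<2,\qquad |\xi_k|<2\log m\quad(1\le k\le4),\qquad h(\beta)>5+\tfrac1{10}\log\sigma
\end{equation}
for $1<\sigma<\Sigma$. At $\sigma=1$ one has $|f|\le e^{-3.5}$, $|a|\le\frac15$, $\xi_4'=1$ and $\beta'=1-a$. Hence $h(\beta)'\ge\frac34-\frac15$ there, and $\Sigma>1$. The path extends to $[1,\Sigma]$.

\subsection{The equations}

One has $\xi_k'=r\,x_0(1)\,M_k/X_0$. The monomials $g_0$ and $g_4$ do not involve $x_0$. By \eqref{apriori}, the coordinates $x_1,\dots,x_4$ change by factors $1+O(\frac{\log m}m)$, while $x_0$ changes by a factor $1+O(\frac{\sigma-1}m)$. Therefore
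\begin{equation}\label{system}
\xi_4'=\frac{1+\eps_1}{R},\qquad \xi_3'=(1+\eps_2)\frac{\xi_4'}{\beta},\qquad \xi_2'=(1+\eps_3)\frac{a\,\xi_4'}{\beta},
\end{equation}
where $\eps_1=O(\frac{\log m}m)$ and $\eps_2,\eps_3=O(\frac{\log m+\sigma-1}{m})$. The last two errors need not be small at the end of a long path. But $\beta$ is large there by \eqref{apriori}, so that $\eps_2/\beta=o(1)$ on all of $[1,\Sigma]$.

\begin{Lem}\label{lem:xi4}
On $[1,\Sigma]$, the number $1/(\sigma\xi_4')$ lies within $o(1)$ of $\Theta$. In particular
\begin{equation}\label{xi4}
|\xi_4'|\le\frac{\frac54+o(1)}{\sigma},\qquad s'\ge\frac{0.975}{\sigma},\qquad |\arg\xi_4'|\le0.125,\qquad s'\ge0.992\,|\xi_4'|.
\end{equation}
\end{Lem}
\proof
By \eqref{system}, $R'=1-1/\beta+o(1)$, which lies within $o(1)$ of $\Theta$ by Lemma~\ref{lem:h}. Also $R(1)=1\in\Theta$. Since $\Theta$ is convex, $R/\sigma$ lies within $o(1)$ of $\Theta$. Apply Lemma~\ref{lem:h}(2).
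\endproof

Put $\zeta:=\xi_4'/\beta$. From \eqref{apriori} and \eqref{xi4},
\begin{equation}\label{zeta}
\int_1^\Sigma|\zeta|\,d\sigma=O(\log\log m),\qquad \int_{m/\log m\le\sigma\le\Sigma}|\zeta|\,d\sigma=o(1).
\end{equation}
From \eqref{system},
\begin{equation}\label{alphabeta}
\beta'=(1-a+\eps_2-a\eps_3)\,\xi_4',\qquad \alpha'=(1+\eps_3)\,e^{\xi_1}\zeta.
\end{equation}

Finally, let $\nu\in\{1,3\}$ be such that $x_0$ has exponent $m+\nu$ in $f$. Differentiate $f$, and use $\xi_1'=f\cdot mx_0'/x_0$ and $|\xi_2'|+|\xi_3'|=O(|\xi_4'|)$. This gives
\begin{equation}\label{df}
\Big(1+\frac{\nu-f}{m}\Big)\xi_1'=f'+\big(1+O(\tfrac1m)\big)f\,\xi_4'.
\end{equation}
The quotient $f'/(1+\frac{\nu-f}m)$ has the primitive $-m\log(1+\frac{\nu-f}m)$. Hence
\begin{equation}\label{xi1}
|\xi_1-f|\le|f(1)|+\big(1+O(\tfrac1m)\big)\int_1^\sigma|f\xi_4'|+O(\tfrac1m).
\end{equation}

\subsection{The a priori bounds improve}

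Put $\Sigma_*:=\max(\Sigma,6.25)$ and $\lambda:=\sigma/\Sigma_*$. Divide the path into four parts $J_1,\dots,J_4$, where $J_i$ is the set of $\sigma\in[1,\Sigma]$ with $\frac{i-1}4\le\lambda\le\frac i4$. Some parts may be incomplete or empty when $\Sigma<6.25$.

Extend the affine function $x_0(\sigma)$ to $\sigma=0$, and let
\[
y(\sigma):=m\log\Big|\frac{x_0(\sigma)}{x_0(0)}\Big|,\qquad D:=\re r-\log|f(1)|,\qquad L:=s(\Sigma).
\]
Then $y(1)=\re r+o(1)$, $4.5\le D=O(\log m)$ and $L=O(\log m)$. The formula for $f$ gives
\[
\log|f|=-D+y-s+\frac{\nu}{m}\big(y-y(1)\big)+o(1).
\]
Since $|f|\le1$, we deduce
\begin{equation}\label{logf}
y\le D+s+o(1),\qquad \log|f|\le-D+y-s+o(1).
\end{equation}
The first inequality is an equality wherever $|f|=1$. Note also that $0.975\log6.25>1.786$.

\begin{Lem}\label{lem:table}
For large $m$, the following upper bounds hold.
\[
\begin{array}{c|cccc}
 & J_1 & J_2 & J_3 & J_4\\ \hline
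|f| & 0.054 & 0.105 & 0.301 & 1\\
|\xi_1-f| & 0.104 & 0.170 & 0.266 & 0.485\\
|\xi_1| & 0.16 & 0.28 & 0.57 & 1.49\\
|e^{\xi_1}| & 1.18 & 1.33 & 1.77 & 4.44\\
\int_{J_i}|\xi_4'| & & 0.87 & 0.51 & 0.36
\end{array}
\]
Moreover, if $\Sigma<6.25$, then $|f(\Sigma)|<1$.
\end{Lem}
\proof
Let $\psi(\lambda):=e^{-6.25(1-\lambda)}\lambda^{-5/4}$. We claim that
\begin{equation}\label{fbound}
|f|\le0.054\,e^{-3s/4}\ \text{ on }J_1,\qquad |f|\le(1+o(1))\,\psi(\lambda)\ \text{ on }J_2\cup J_3\cup J_4.
\end{equation}

Suppose first that $\Sigma\ge6.25$. The function $|x_0(\sigma)|$ is convex on $[0,\Sigma]$, and $y(\Sigma)\le D+L+o(1)=O(\log m)$. Hence $y\le\lambda(D+L)+o(1)$. By \eqref{logf}, up to $o(1)$,
\[
\log|f|\le-(1-\lambda)(D+L)+(L-s)=-(1-\lambda)(D+s)+\lambda(L-s).
\]
By \eqref{xi4}, $D+L>6.286$ and $L-s\le(\frac54+o(1))\log\frac1\lambda$. The first expression gives the bound by $\psi$. On $J_1$ the second is at most $-\frac34(4.5+s)+\frac5{16}\log4+o(1)<-2.94-\frac34s$, and $e^{-2.94}<0.054$.

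Suppose now that $\Sigma<6.25$. Then $y\le\sigma+o(1)$, so $\log|f|\le-4.5+6.25\lambda-s+o(1)$. On $J_1$ this is less than $-2.93-s$, and $e^{-2.93}<0.054$. On the other parts, $s\ge1.786+0.975\log\lambda$ gives $\log|f|\le\log\psi(\lambda)-0.03$. This proves \eqref{fbound}. It also proves the last assertion, because $\psi\le1$ on $[\frac14,1]$.

The functions $\psi$ and $\psi/\lambda$ are logarithmically convex, hence convex. At $\lambda=\frac14,\frac12,\frac34$, the values of $\psi$ are less than $0.053$, $0.105$, $0.301$, and those of $\psi/\lambda$ are less than $0.209$, $0.210$, $0.401$. Both functions equal $1$ at $\lambda=1$. This gives the first row.

By \eqref{xi4}, $\int_{J_1}|f\xi_4'|\le\frac43\cdot\frac{0.054}{0.992}<0.073$. On $J_2,J_3,J_4$ the integrand is at most $(\frac54+o(1))\psi\,d\lambda/\lambda$. The trapezoidal rule bounds the three integrals from above by $0.066$, $0.096$ and $0.219$. As $|f(1)|\le e^{-3.5}<0.031$, inequality \eqref{xi1} gives the second row, and then the next two. The last row follows from \eqref{xi4}.
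\endproof

\begin{Lem}\label{lem:a}
For large $m$, one has $|a|\le0.28$ on $J_1$, \ $|a|\le0.5$ on $J_2\cup J_3$, and $|a|\le1.25$ on $J_4$.
\end{Lem}
\proof
By \eqref{alphabeta} and Lemma~\ref{lem:table}, $|\alpha'|=O(|\zeta|)$. If $|\alpha(1)|\ge\sqrt{\log m}$, then \eqref{zeta} shows that $a=o(1)$. So assume $h(\alpha(1))\ge5$. By \eqref{zeta} again, $\alpha$ varies by $o(1)$ on $\{\sigma\ge m/\log m\}$. It thus suffices to estimate $\alpha$ on $\{\sigma\le m/\log m\}$, where $\eps_2,\eps_3=o(1)$.

Work first on $J_1$, as long as $|a|\le0.3$. Let $\chi:=\arg\beta$, so that $|\chi|<1.715$. By \eqref{alphabeta}, \eqref{xi4} and $|\xi_1|\le0.16$,
\[
|\alpha'|\le1.18\,|\zeta|,\qquad |\arg\alpha'|\le|\chi|+0.29.
\]
Where $|\chi|\le1.1$, the function $h(\alpha)$ is non-decreasing by \eqref{dh}, since $\cos1.39>\frac17$. Where $|\chi|\ge1.1$, we use $\cos2.005>-0.421$ to get
\[
h(\alpha)'\ge-1.18\,\big(\tfrac78\cdot0.421+\tfrac18\big)|\zeta|\ge-0.585\,|\zeta|.
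\]
In this second region the argument of $\beta$ moves towards $0$. Indeed $\chi'=\operatorname{Im}\big((1-a+o(1))\zeta\big)$ and $|\arg\zeta+\chi|\le0.125$, so that
\[
|\chi|'\le-\big(\sin0.975-0.3-o(1)\big)|\zeta|\le-0.52\,|\zeta|.
\]
The second region is therefore an initial interval, on which $\int|\zeta|\le0.615/0.52<1.19$. Since $0.585\cdot1.19<0.7$, we get $|\alpha|\ge h(\alpha)\ge4.3$ and $|a|\le1.18/4.3<0.28$. By continuity these bounds hold on all of $J_1$.

On the rest of the path $|\beta|\ge5$. By Lemma~\ref{lem:table}, the total variation of $\alpha$ there is at most
\[
\tfrac15\,(1.33\cdot0.87+1.77\cdot0.51+4.44\cdot0.36)+o(1)<0.74.
\]
Hence $|\alpha|\ge3.56$. Finally $1.77/3.56<0.5$ and $4.44/3.56<1.25$.
\endproof

\begin{Lem}\label{lem:exit}
For large $m$, one has $|f(\Sigma)|=1$ and $6.25\le\Sigma\le(2+o(1))m$.
\end{Lem}
\proof
By \eqref{dh}, \eqref{xi4} and \eqref{alphabeta},
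\[
h(\beta)'\ge\big(0.743-|a|-|\eps_2|-2|\eps_3|\big)\,|\xi_4'|.
\]
The integral of the error terms over $[1,\sigma]$ is $O(\frac{\log m}m\log\sigma+\frac{\sigma-1}m)$. This is $o(1)\log\sigma$, because $\sigma\le3m$.

By Lemma~\ref{lem:a}, the main term is at least $0.45/\sigma$ on $J_1$ and at least $0.23/\sigma$ on $J_2\cup J_3$. Its integral over any part of $J_4$ is at least $-0.507\cdot0.36>-0.19$. So its integral over $[1,\sigma]$ is at least $0.23\log\sigma$ when $\lambda\le\frac34$. When $\lambda\ge\frac34$, it is at least
\[
0.45\log\frac{\Sigma_*}4+0.23\log3-0.19\ \ge\ 0.13\log\Sigma_*,
\]
since $\Sigma_*\ge6.25$. Thus $h(\beta)\ge5+0.12\log\sigma$ on $[1,\Sigma]$.

The other bounds in \eqref{apriori}, except the one on $f$, improve as well. We have $|a|\le1.25$ and $|\xi_1|\le1.49$. By \eqref{system}, \eqref{xi4} and \eqref{zeta},
\begin{equation}\label{sizes}
|\xi_4|\le1.3\log m,\qquad |\xi_2|+|\xi_3|=O(\log\log m).
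\end{equation}
Moreover \eqref{logf} gives $|x_0(\Sigma)|\le(1+o(1))|x_0(1)|$, whence $\Sigma\le(2+o(1))m<3m$. By maximality of $\Sigma$, we must have $|f(\Sigma)|=1$. Then $\Sigma\ge6.25$ by Lemma~\ref{lem:table}.
\endproof

\subsection{The endpoint}

\begin{proof}[End of proof of Proposition~\ref{prop:return}]
By Lemma~\ref{lem:exit}, $\Sigma$ is the first time at which $|r_0|=1$.

(1) The coordinates $x_1,\dots,x_4$ do not vanish. Also $|M_3/M_4|=|\xi_3'/\xi_4'|\le\frac15+o(1)$, so $X$ is nowhere radial on the path.

(2) We check that (S1)--(S4), with $j=1$, hold with strict inequalities at the endpoint. There $y(\Sigma)=D+L+o(1)$ with $L>1.786$, and $|x_0(\Sigma)/x_0(1)|=1+o(1)$. Put
\[
\eta:=m\Sigma\,\frac{x_0'}{x_0(\Sigma)}=m\Big(1-\frac{x_0(0)}{x_0(\Sigma)}\Big).
\]
Then $|\eta|\le(2+o(1))m$, and
\begin{equation}\label{eta}
\re\eta\ge m\big(1-e^{-y(\Sigma)/m}\big)=y(\Sigma)-o(1)>6.28.
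\end{equation}

{\sl Condition} (S1). At the endpoint $r_4=M_0/M_4=\eta/(\Sigma\xi_4')$. Lemmas~\ref{lem:xi4} and~\ref{lem:h}(2) give
\[
h(r_4)\ge\tfrac{511}{640}\re\eta+\big(\tfrac1{640}-o(1)\big)|\eta|\ge\big(\tfrac45-o(1)\big)\re\eta>5.
\]

{\sl Condition} (S2). At the endpoint $r_3=\beta/(1+\eps_2)$, and $|r_3|=(1+o(1))|\beta|$ because no coordinate has changed its modulus by more than a factor $1+o(1)$. If $|\beta|>2\sqrt{\log m}$, then $|r_3|>\sqrt{\log m}$. Otherwise \eqref{apriori} gives $\log\Sigma\le20\sqrt{\log m}$. Then $\eps_2=O(m^{-1/2})$ and $r_3=\beta+o(1)$, so $h(r_3)\ge5+\frac1{10}\log6.25-o(1)>5$.

{\sl Condition} (S3). At $\sigma=1$ one has $|M_0/M_2|=|r_2r_3|\ge25$. Between the two ends of the path, $\log|M_0/M_2|$ increases by $\re(\xi_4-\xi_1)+o(1)$. At the endpoint $|M_0/M_2|=1/|r_1|$, since $|r_0|=1$. By Lemma~\ref{lem:table},
\[
\re r_0-\log|r_1|\ge\log25+L-|\xi_1-f|-o(1)>3.218+1.786-0.49>4.5.
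\]

{\sl Condition} (S4). At the endpoint $|r_4|\le3m$. By \eqref{sizes} and Lemma~\ref{lem:table}, the quantities $|M_0/M_3|$ and $|M_0/M_2|$ are multiplied by less than $m^{3/2}$ between the two ends. Their initial values are $|r_3|\le m^2$ and $|r_2r_3|\le m^4$. Their final values are $|r_3r_4|$ and $1/|r_1|$.

(3) and (4). At a point of $S_0$, each $|M_k|$ is at most $|M_4|$. Along the integral curve through this point we therefore have
\begin{equation}\label{dlogr}
d\log r_4=\theta\cdot m\,\frac{dx_4}{x_4},\qquad \theta=1-\frac1{r_3}+O(\tfrac1m),
\end{equation}
and $\theta$ lies within $o(1)$ of $\Theta$. Since $\xi_4'(1)=1$, this gives the first half of (3). It also shows that $\Gamma_0$ is transverse to the leaf and that $\phi$ is a coordinate on their intersection. At the endpoint, \eqref{df} and \eqref{eta} give
\[
\Sigma\,(\log|f|)'\ge\re\Big[\Big(1+\frac{\nu-f}m\Big)\eta\Big]-\frac54-o(1)\ge6.28-2-\frac54-o(1)>0.
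\]

Now let the starting point move on its integral curve in $\bc^5$, staying over $\Gamma_0$. By \eqref{dlogr}, its coordinate $x_0$ satisfies $m\,dx_0/x_0=ir\theta^{-1}d\phi$. Hence the function $x_0(\phi,\sigma)$ of Definition~\ref{def:path} satisfies
\[
\frac{\partial x_0/\partial\phi}{i\,\partial x_0/\partial\sigma}=\frac1\theta\Big(1+\frac{\sigma-1}m\,r\Big)+\sigma-1.
\]
The real part of the right-hand side is at least $0.9\,\sigma$. Since $X_0\ne0$ on the path, $x_0$ is a local coordinate on the integral curve. This proves the assertion on the local diffeomorphism.

It also follows that the coordinate $x_0$ of the endpoint satisfies $m\,|dx_0/x_0|\ge(0.9-o(1))\,\Sigma\,|d\phi|$. The analogue of \eqref{dlogr} on $S_1$, where $|\theta|\ge0.8-o(1)$, then gives
\[
|d\arg r_0|\ge(0.72-o(1))\cdot6.25\,|d\phi|>4\,|d\phi|.\qedhere
\]
\end{proof}

\section{Cycle of length five: an invariant set without singular points}

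From now on $m$ is large and fixed. Let $Q\subset\bp^4$ be the union of the paths of Proposition~\ref{prop:return}, for all $j$. It is compact, and at each of its points at most one coordinate vanishes.

\begin{Prop}\label{prop:five}
Let $X$ be cyclic, and let $O$ be a neighborhood of $Q$. For every homogeneous field $Z$ of degree $d$ close enough to $X$, the foliation $\cf_Z$ has a non-empty compact invariant set $\Lambda_1\subset O$ without singular points.
\end{Prop}
\proof
Keep the functions $r_k$ and the sets $\Gamma_j$, $S_j$ associated with $X$, but use the paths of $Z$. The $S_j$ are compact, and the paths of $X$ reach $\Gamma_{j+1}$ transversally. So the time $\Sigma$, the paths and the map $\Phi$ depend continuously on $Z$ in the $C^1$ topology. For $Z$ close to $X$, the four assertions of Proposition~\ref{prop:return} therefore remain true, and the paths lie in $O$.

Let $S$ be the disjoint union of the $S_j$, and let $K:=\bigcap_{n\ge0}\Phi^n(S)$. This set is compact and non-empty, and $\Phi(K)=K$. For $x\in K\cap S_j$, let $I(x)$ be the arc centered at $x$, in the intersection of its leaf with $\Gamma_j$, on which $\phi$ varies by $\eps$ on each side. Since $K$ is a compact subset of the interior of $S$, we can choose $\eps>0$ so that all these arcs lie in $S$.

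By assertion (4), $\Phi(I(x))\supset I(\Phi(x))$. Every point of $K$ has a preimage in $K$. By induction, $I(x)\subset\Phi^n(S)$ for all $x\in K$ and all $n$. Hence $I(x)\subset K$.

Let $\Lambda_1$ be the union of the paths issued from $K$. It is compact and has no singular point. We check that it contains a leafwise neighborhood of each of its points. For an interior point of the path of $x$, such a neighborhood is swept out by the paths issued from $I(x)$, by assertion (4).

An end of a path is a point $x\in K\cap S_j$ for some $j$. Write $x=\Phi(x^-)$ with $x^-\in K$. By assertions (3) and (4), the paths issued from $I(x)$ cover the side $\{|r_{j-1}|\ge1\}$ of a leafwise neighborhood of $x$. Those issued from $I(x^-)$ cover the side $\{|r_{j-1}|\le1\}$.

Thus $\Lambda_1$ meets every leaf in an open and closed subset, and it is invariant.
\endproof

Theorem~\ref{thm:jouanolou} follows, since the Jouanolou field is cyclic.

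\section{Cycle of length three: an invariant set near a plane}

In this section $z=(z_0,z_1,z_2):=(x_1,x_3,x_4)$, with indices in $\bz/3$. The field $Y$ of \eqref{XY} reads $\dot z_i=z_{i-1}^d$, $\dot x_0=\dot x_2=0$. Subscripts $t$ and $\bar t$ denote derivatives along integral curves with respect to complex time.

\subsection{A potential without saddle points}

The exponent $d+1$ below is that of Gehlawat, who proves the corresponding statement for all $d\ge2$ with a similar potential \cite[Theorem~6.1]{G1}. We include a short proof for large $d$.

\begin{Lem}\label{lem:potential}
Let $d$ be large. For small $\eps>0$, the function $F:=\sum|z_i|^{d+1}+\eps\|z\|^{d+1}$ satisfies $F_{t\bar t}>|F_{tt}|$ along $Y$ at every $z\ne0$ where $F_t=0$.
\end{Lem}
\proof
Let $P:=\frac4{d+1}\sum|z_i|^{d+1}$, \ $w_i:=|z_i|^{d-1}\bar z_i\,z_{i-1}^d$ and $b_i:=|z_i|^{-d-1}$. Then $P_t=2\sum w_i$, and where $z_0z_1z_2\ne0$,
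\[
P_{t\bar t}=(d+1)\sum b_i|w_i|^2,\qquad P_{tt}=(d-1)\sum b_iw_i^2+2d\sum b_{i-1}w_{i-1}w_i.
\]
Near the point $(1,0,0)$, with $z_0=1$, this gives
\[
P_{t\bar t}-|P_{tt}|\ge2|z_1|^{d-1}-6d\,|z_1z_2|^{d-1}\ge0.
\]
At this point the function $\|z\|^{d+1}$ has $t\bar t$-derivative $\frac{d+1}2$ and $tt$-derivative $0$. So $F_{t\bar t}>|F_{tt}|$ on neighborhoods of the three vertices of $\bp^2$ which do not depend on $\eps$. If $P_t=0$ and one coordinate vanishes, then $[z]$ is a vertex. By compactness, it remains to prove $P_{t\bar t}>|P_{tt}|$ when $\sum w_i=0$ and $z_0z_1z_2\ne0$.

In this case $2w_{i-1}w_i=w_{i+1}^2-w_{i-1}^2-w_i^2$, so
\[
P_{tt}=\sum_j w_j^2\,\big(d(b_{j+1}-b_{j-1})-b_j\big).
\]
Let $s_j:=|w_j|=|z_jz_{j-1}|^d$ and $q:=1+\frac1d$. Then $b_{j+1}=s_j^q/|z_0z_1z_2|^{d+1}$. So it is enough to show that $\sum s_j^2\delta_j>0$, where
\[
\delta_j:=(d+1)s_{j-1}^q-\big|d(s_j^q-s_{j+1}^q)-s_{j-1}^q\big|.
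\]
Normalize by $\max s_j=1$. The triangle inequality gives $\Delta_j:=s_{j-1}-|s_j-s_{j+1}|\ge0$. Put $E:=\sum s_j|\log s_j|<2$. Since $0\le d(s-s^q)\le s|\log s|$ on $[0,1]$,
\[
\delta_j\ge d\big(s_{j-1}^q-|s_j^q-s_{j+1}^q|\big)\ge d\Delta_j-E.
\]
Near $(s_{j-1},s_j,s_{j+1})=(1,1,0)$, the expression inside the absolute value in $\delta_j$ is positive, so the same computation gives $\delta_j\ge2s_{j-1}^q-E$. As $E$ is small there, the sum is positive on a neighborhood of this point which does not depend on $d\ge2$.

On the normalized triples outside these three neighborhoods, all $s_j$ are positive, and $\Delta_j>0$ when $s_{j-1}=1$. By compactness $\sum s_j^2\Delta_j\ge c_0>0$ there, with $c_0$ independent of $d$. Hence $\sum s_j^2\delta_j\ge c_0d-6>0$ for large $d$.
\endproof

\subsection{Persistence in $\bp^4$}

Put $\rho:=\frac1{d+1}\log F(z)$ on $\{z\ne0\}\subset\bc^5$. This function is of class $C^3$ and plurisubharmonic, and $\rho(\mu x)=\rho(x)+\log|\mu|$.

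For a homogeneous field $Z$, let $\kappa_Z:=\sum Z_k\,\partial_k\rho$; this is $\rho_t$ along the integral curves of $Z$. Where $\kappa_Z\ne0$, consider the real vector fields
\[
W_Z:\ \dot x=\frac{Z(x)}{\kappa_Z(x)},\qquad H_Z:\ \dot x=\frac{i\,Z(x)}{\kappa_Z(x)}.
\]
They descend to $\bp^4$. They vanish at singular points and span the tangent plane of the leaf at regular points. Up to a positive factor, $W_Z$ is the leafwise gradient of $\rho$, as used in \cite{AD}. A computation in the time coordinate gives, dropping the index $Z$,
\begin{equation}\label{WH}
W\rho=2,\qquad W\log|\kappa|\ge\frac{\rho_{t\bar t}-|\rho_{tt}|}{|\kappa|^2},\qquad [W,H]=-\frac{2\rho_{t\bar t}}{|\kappa|^2}\,H.
\end{equation}
Since $\rho_{t\bar t}\ge0$, the forward flow of $W$ maps $H$ to a multiple of $H$ by a factor at least $1$.

\begin{Prop}\label{prop:three}
Let $d$ be large, let $X$ and $Y$ be given by \eqref{XY}, let $c\ne0$, and let $O'$ be a neighborhood of $\Pi$. For every $Z$ close enough to $X+cY$, the foliation $\cf_Z$ has an infinite compact invariant set $\Lambda_2\subset O'$.
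\end{Prop}
\proof
Consider on $\{z\ne0\}\subset\bp^4$ the functions
\[
G:=|\kappa_Y|\,e^{-(d-1)\rho},\qquad N:=\|(x_0,x_2)\|\,e^{-\rho}.
\]
The first depends only on $[z]$. By Lemma~\ref{lem:potential}, $\rho_{t\bar t}>|\rho_{tt}|$ along $Y$ on the set $\{G=0\}$. This has two consequences. First, by \eqref{WH} and compactness, $W_YG>0$ on $\{G=\eps_0\}$ for all small $\eps_0>0$. Second, $\kappa_Y$ is a submersion at its zeros. So $\{G=0\}\cap\Pi$ is a submanifold of real codimension $2$ in $\Pi$, and its complement is connected.

The point $p_1\in\Pi$ given by $z=(1,1,1)$ is singular for $Y$. Its eigenvalues in $\bp^4$ are $de^{\pm2\pi i/3}-1$, $-1$, $-1$, so it is non-degenerate. Let $\omega$ be a primitive root of unity of order $d^3-1$. The symmetry $z_i\mapsto\omega^{d^i}z_i$ of $Y$ maps $p_1$ to another non-degenerate singular point $p_2\in\Pi$. At both points $G\ne0$. Fix $\eps_0$ so small that $p_1$ and $p_2$ are joined by an arc in $\{G>\eps_0\}\cap\Pi$.

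For $\delta>0$, let $V$ be the connected component containing this arc of the compact set $\{G\ge\eps_0,\ N\le\delta\}$. By \eqref{WH}, $W_YN=-2N$. The field $X$ vanishes to order two along $\Pi$. So for small $\delta$ the function $\kappa_{X+cY}$ has no zero on $V$, and $W_{X+cY}=W_Y+O(N^2)$ there. Fix $\delta$ so small that $V\subset O'$ and that, for $Z=X+cY$,
\[
W_ZG>0\ \text{ on }V\cap\{G=\eps_0\},\qquad W_ZN<0\ \text{ on }V\cap\{N=\delta\}.
\]
These conditions persist for $Z$ close to $X+cY$. The points $p_1,p_2$ are non-degenerate singular points of $X+cY$, so they persist as singular points of $Z$ in $V$.

Fix such a $Z$, and denote by $W^\tau$ the flow of $W_Z$. For $\tau>0$ it maps $V$ into its interior. The set
\[
\Lambda_2:=\bigcap_{\tau\ge0}W^\tau(V)
\]
is compact and connected, lies in the interior of $V$, and is invariant by $W^\tau$ for all real $\tau$. It contains two singular points, so it is infinite.

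For $x\in\Lambda_2$, let $I(x)$ be the piece of the $H_Z$-orbit of $x$ corresponding to times in $[-\eps,\eps]$. Choose $\eps>0$ so that all these pieces lie in $V$. By the remark following \eqref{WH},
\[
I(x)\subset W^\tau\big(I(W^{-\tau}(x))\big)\subset W^\tau(V)\qquad(\tau\ge0).
\]
Hence $I(x)\subset\Lambda_2$. So $\Lambda_2$ is invariant by both $W_Z$ and $H_Z$, and it contains a leafwise neighborhood of each of its regular points. Being closed, it is invariant.
\endproof

\begin{proof}[End of proof of Theorem~\ref{thm:main}]
Fix a large $d$, and let $X$ and $Y$ be given by \eqref{XY}. Two coordinates vanish on $\Pi$, so $Q\cap\Pi=\emptyset$. Choose disjoint neighborhoods $O$ of $Q$ and $O'$ of $\Pi$.

Let $\mathscr N_1$ be an open neighborhood of $X$ on which Proposition~\ref{prop:five} holds. Choose $c\ne0$ with $X+cY\in\mathscr N_1$. Let $\mathscr N_2$ be an open neighborhood of $X+cY$ on which Proposition~\ref{prop:three} holds. Let $\mathscr U$ be the set of foliations $\cf_Z$, with $Z\in\mathscr N_1\cap\mathscr N_2$, whose singular points are all non-degenerate. It is open and non-empty in $\Fol_d(\bp^4)$.

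Every $\cf\in\mathscr U$ has disjoint compact invariant sets $\Lambda_1\subset O$ and $\Lambda_2\subset O'$. The first is non-empty and has no singular point, so it contains a leaf $L_1$. The second is infinite while the singular set is finite, so it contains a leaf $L_2$. The closures of $L_1$ and $L_2$ are disjoint. By Theorem~\ref{thm:average}, each of them supports a directed harmonic current of mass $1$.
\end{proof}

\end{document}
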